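\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}
\title{On squarefree numbers in arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every modulus $q$ the squarefree numbers up to $x$ are
equidistributed among the reduced residue classes modulo $q$ as soon as
$x\geq q^{3-\sqrt3+\eps}$. In particular, each of these classes contains a
squarefree number of size $O(q^{1.268})$. For general $q$, the previous
exponents were $3/2$ for the first statement and $13/9$ for the second.
\end{abstract}

\maketitle

\section{introduction}
\noindent Let $k\geq2$. A positive integer is {\em $k$-free} if no $k$th power
of a prime divides it. For coprime integers $a$ and $q\geq1$, put
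\[
Q_k(x;q,a)=\#\{n\leq x:\ n\equiv a \pmod q,\ n \text{ is $k$-free}\},
\]
and let $\ell_k(q,a)$ be the least $k$-free number in the class of $a$. It is
conjectured that
\begin{equation}\label{asym}
Q_2(x;q,a)\sim\frac xq\prod_{p\nmid q}\Big(1-\frac1{p^2}\Big)
\end{equation}
for all $q\leq x^{1-\eps}$, and hence that $\ell_2(q,a)\ll q^{1+\eps}$. In 1958
Prachar \cite{Pr} proved (\ref{asym}) for $q\leq x^{2/3-\eps}$, and showed that
$\ell_k(q,a)\ll q^{1+1/k+\eps}$. Erd\H os \cite{Er} and Hooley \cite{Ho}
sharpened his estimates without changing these exponents.

Heath-Brown \cite{HB} later proved that $\ell_2(q,a)\ll q^{13/9+\eps}$. For
squarefree $q$, Nunes \cite{Nu} obtained (\ref{asym}) in the range
$q\leq x^{25/36-\eps}$, which gives $\ell_2(q,a)\ll q^{36/25+\eps}$. For $q$
both squarefree and smooth, Mangerel \cite{Ma} reached $q\leq x^{196/261-\eps}$.
To our knowledge, the problem of passing the exponent $2/3$ in (\ref{asym}) for
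all moduli has remained open. We solve it here. Implied constants depend only on
$k$ and $\eps$ unless a subscript is shown.

\begin{theorem}\label{main}
If $1\leq q\leq x$ and $(a,q)=1$, then
\[
Q_k(x;q,a)=\frac xq\prod_{p\nmid q}\Big(1-\frac1{p^k}\Big)
+O\Big(x^{\eps}\Big(\frac{x}{q^{\sqrt3-1}}\Big)^{1/k}\Big).
\]
In particular, {\rm(\ref{asym})} holds for $q\leq x^{(3+\sqrt3)/6-\eps}$, and
\[
\ell_k(q,a)\ll q^{1+\frac{2-\sqrt3}{k-1}+\eps}.
\]
\end{theorem}

Here $(3+\sqrt3)/6=0.788\ldots$, while $25/36=0.694\ldots$ and
$196/261=0.750\ldots$. Thus the theorem also improves the results quoted for
special moduli. It falls short of the conjectured exponent $1$.

One pigeonhole step in our proof echoes Solymosi's argument \cite{So} for sets with distinct
consecutive differences. He cuts an ordered set into blocks and compares two
facts: many consecutive elements must share a block, and such close pairs are
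scarce. We work with the solutions of $u^kv\equiv a\pmod q$, with runs of
consecutive solutions in place of pairs. First we order
the solutions by $u$. A run inside a short block lies on an algebraic curve of
bounded degree. Then we order the solutions along that curve. If there are many
of them, some run is very short, and this makes the equation of the curve so
small that it vanishes at every solution in a much longer block. Hence a crowded
stretch is paid for by the empty space around it.

The tools have earlier sources. The lattice of polynomials comes from
Coppersmith's method \cite{Co}; its analogue for $k=1$ is the first lattice of
Boneh and Durfee \cite{BD}. The determinant estimate is that of Bombieri and
Pila \cite{BP}. That a curve with many points has a small equation was used by
Ellenberg and Venkatesh \cite{EV} and by Walsh \cite{Wa}. Paying for a crowded
arc by the gap next to it is familiar from the major arcs of Huxley and Sargos
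\cite{HS}. In two variables Coppersmith's method normally has to assume that a
second, independent auxiliary polynomial exists. Lemma \ref{small} below lets us
count solutions without that assumption.

\medskip

Section 3 treats two progressions at once. As an application we find small
squarefree solutions of $q_2n_1-q_1n_2=1$.

\medskip

All of these results rest on the following count.

\begin{theorem}\label{count}
Let $q\geq2$ and $(a,q)=1$. Let $V=q^\beta$ with $0\leq\beta\leq1$, let
$U\geq1$, and suppose that $U^kV\geq q$. Put $\omega=\sqrt{1-\beta+\beta^2}$.
Then the number $N$ of integer solutions of
\[
u^kv\equiv a\pmod q,\qquad 1\leq u\leq U,\quad 1\leq v\leq V,
\]
satisfies
\[
N\ll q^{\eps}\Big(\frac{U^kV}{q^{2\omega-1}}\Big)^{1/k}
\leq q^{\eps}\Big(\frac{U^kV}{q^{\sqrt3-1}}\Big)^{1/k}.
\]
\end{theorem}

\section{Consecutive solutions}

\noindent{\em Proof of Theorem \ref{count}.} The second inequality holds because
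$\omega\geq\sqrt3/2$. Put
\[
\psi=2\omega-1-\beta,\qquad X=q^{\psi/k-\eps}.
\]
We have to prove that $N\ll U/X$. Since $V\leq q$, each $u$ occurs in at most
one solution, so $N\leq U$. We may therefore assume that $\psi>k\eps$, and that
$q$ is large in terms of $k$ and $\eps$. The congruence is periodic in $u$, so
we may also assume that $U\leq q$. From $\omega\leq1$ we get $\psi\leq1-\beta$,
and then $U^k\geq q^{1-\beta}$ gives $1<X<U$.

Choose $U_0\in[U,2U)$ so that $U_0/X$ is a power of two. From now on a
{\em solution} is an integer point $(u,v)$ of $(0,U_0]\times[1,V]$ satisfying
the congruence. The {\em blocks} are the intervals obtained from $(0,U_0]$ by
repeated halving, down to length $X$, including $(0,U_0]$ itself. A solution is
{\em over} the block $I$ if $u\in I$.

\medskip

We first construct polynomials that take integer values at the solutions. Let
\[
w=\frac{u^kv-a}{q},\qquad R=\Z[u,v,w]\subset\Q[u,v].
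\]
Every element of $R$ has this property. For $i,j\geq0$ put
\[
\nu=\nu(i,j)=\min(\lfloor i/k\rfloor,j),\qquad
B_{ij}=u^{i-k\nu}v^{j-\nu}w^{\nu}.
\]
Then $B_{ij}$ is $q^{-\nu}u^iv^j$ plus a linear combination of the monomials
$u^{i-kl}v^{j-l}$ with $1\leq l\leq\nu$. So the $B_{ij}$ form a basis of
$\Q[u,v]$. The relation $u^kv=a+qw$ reduces every monomial in $u,v,w$ to an
integer combination of the $B_{ij}$. Hence they form a $\Z$-basis of $R$, and
\[
R\cong\Z[u,v,W]/(u^kv-a-qW).
\]

For every prime $p$ the ring $R/pR$ is an integral domain. Indeed, if $p\nmid q$
it is a polynomial ring in $u$ and $v$. If $p\mid q$, then $p\nmid a$, so
$u^kv-a$ is irreducible modulo $p$. Call $F\in R$ {\em primitive} if it lies in
no ideal $pR$. Every nonzero rational polynomial has a primitive rational
multiple, and products of primitive elements are primitive. It follows that
\begin{equation}\label{gauss}
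F\text{ primitive},\quad G\in\Q[u,v],\quad FG\in R
\quad\Longrightarrow\quad G\in R.
\end{equation}

For integers $J,C\geq0$ let
\[
\Pi(J,C)=\{(i,j)\in\Z^2:\ 0\leq j\leq J,\ 0\leq i\leq C+kj\},
\]
and let $P(J,C)$ be the real span of the monomials $u^iv^j$ with
$(i,j)\in\Pi(J,C)$. Its dimension is
\begin{equation}\label{dim}
|\Pi(J,C)|=(J+1)(C+1+kJ/2).
\end{equation}
The $B_{ij}$ with $(i,j)\in\Pi(J,C)$ form a basis of $P(J,C)$, and hence a
$\Z$-basis of the lattice $\Lambda(J,C)=R\cap P(J,C)$.

Fix a block $I=(u_0,u_0+mX]$ and write $m=q^\kappa$. Thus $m$ is an integer and
$0\leq\kappa\leq2$. Use the coordinates
\[
\xi=\frac{u-u_0}{mX},\qquad \eta=\frac vV,
\]
in which the solutions over $I$ lie in the unit square. Let $\|F\|_I$ be the
Euclidean norm of the coefficient vector of $F$ as a polynomial in $\xi,\eta$.
For polynomials of bounded degree, $|F|\ll\|F\|_I$ on the unit square, and by
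compactness $\|FG\|_I\asymp\|F\|_I\|G\|_I$. The constants here depend only on
the degree bound.

The monomials $\xi^i\eta^j$ with $(i,j)\in\Pi(J,C)$ are an orthonormal basis of
$P(J,C)$. The matrix expressing the $B_{ij}$ in this basis is triangular, with
diagonal entries $(mX)^iV^jq^{-\nu(i,j)}$. So the covolume $\Delta(J,C)$ of
$\Lambda(J,C)$ satisfies
\[
\log_q\Delta(J,C)=\Big(\frac\psi k+\kappa-\eps\Big)\sum i+\beta\sum j-\sum\nu(i,j),
\]
where the sums run over $\Pi(J,C)$. The pairs with $\nu(i,j)\geq l$ form a
translate of $\Pi(J-l,C)$, and so $\sum\nu(i,j)=\sum_{l=1}^J|\Pi(J-l,C)|$. Thus
all three sums are cubic polynomials in $J$ and $C$. Their homogeneous cubic
parts are, in order,
\[
\sigma(J,C)=\frac{C^2J}2+\frac{kCJ^2}2+\frac{k^2J^3}6,\qquad
\frac{CJ^2}2+\frac{kJ^3}3,\qquad \frac{CJ^2}2+\frac{kJ^3}6 .
\]
The value of $\psi$ was chosen so that
\[
1-\beta-\psi=2(1-\omega),\qquad \psi(\psi+2\beta-1)=3(1-\omega)^2.
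\]
Put $\gamma=k(1-\omega)/\psi$, so that $0\leq\gamma\leq1/\eps$. Comparing the
coefficients of $C^2J$, $CJ^2$ and $J^3$, we obtain
\begin{equation}\label{covol}
\log_q\Delta(J,C)=\frac{\psi}{2k}J(C-\gamma J)^2+(\kappa-\eps)\sigma(J,C)+\theta(J,C),
\end{equation}
where $\theta$ is a polynomial of degree at most two with coefficients $O(1)$.

\begin{lemma}\label{aux}
There is a constant $E=E(k,\eps)\geq2$ such that, for every block $I$ of length
$X$, some nonzero $G\in R$ of degree at most $E$ vanishes at all solutions over
$I$.
\end{lemma}

\begin{proof}
Here $\kappa=0$. By (\ref{covol}),
\[
\log_q\Delta(n,\lceil\gamma n\rceil)\leq-\eps n^3/6+O(n^2).
\]
Fix $n=n(k,\eps)$ so that the right side is at most $-1$. Minkowski's theorem
gives a nonzero $G\in\Lambda(n,\lceil\gamma n\rceil)$ with
$\|G\|_I\ll q^{-1/d}$, where $d=O(1)$ is the rank of the lattice. For large $q$,
the values of $G$ at the solutions over $I$ are integers of absolute value less
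than $1$.
\end{proof}

The next step uses the Yomdin--Gromov parametrization theorem \cite{Gr,Bu} in
the following form. Given positive integers $E$ and $S$, there is a number
$c_0(E,S)$ with this property: the zeros in $[0,1]^2$ of any nonzero real
polynomial of degree at most $E$ are covered by the images of at most $c_0(E,S)$
maps $\phi:(0,1)\to[0,1]^2$ of class $C^S$, all of whose derivatives of order at
most $S$ are bounded by $1$.

\begin{lemma}\label{small}
There are constants $K\geq2$ and $c>0$, depending only on $k$ and $\eps$, for
which the following holds. Let $I$ be a block of length $mX$. Let $F\in R$ be
primitive, irreducible over $\Q$, and of degree at most $E$. If $F$ vanishes at
$Km$ or more solutions over $I$, then $\|F\|_I\leq q^{-c}$.
\end{lemma}

\begin{proof}
Let $e$ and $f$ be the largest values of $j$ and of $i-kj$, respectively, among
the monomials $u^iv^j$ of $F$. An irreducible polynomial in $u$ alone vanishes
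at no more than one solution, and $v$ vanishes at none. Hence $1\leq e\leq E$
and $0\leq f\leq E$.

Let $n$ be a large integer, to be fixed at the end in terms of $k$ and $\eps$.
Write $P',\Lambda',\Delta'$ for the space, lattice and covolume belonging to
\[
(J,C)=(n,\lceil\gamma n\rceil),
\]
and $P,\Lambda,\Delta$ for those belonging to $(n+e,\lceil\gamma n\rceil+f)$.
The maxima of $j$ and of $i-kj$ are both additive when polynomials are
multiplied. Therefore the multiples of $F$ in $P$ form exactly the subspace
$FP'$. By (\ref{gauss}),
\begin{equation}\label{sat}
\Lambda\cap FP'=F\Lambda'.
\end{equation}
Put $r=\dim P-\dim P'$.

Choose an integer $S=S(k,\eps,n)$ larger than $E$ times the degree of every
polynomial in $P$, and let $K=c_0(E,S)S$. Parametrize the curve $F=0$ in the
coordinates $\xi,\eta$. One of the maps $\phi$ covers at least $Sm$ solutions.
Assign a parameter $\tau\in(0,1)$ to each of them, and list them in increasing
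order of $\tau$. The list contains $m$ disjoint runs of $S$ consecutive
solutions. In one of these runs, any two parameters differ by at most $1/m$.

By B\'ezout's theorem, a rational polynomial in $P$ that vanishes on this run is
divisible by $F$. Evaluation on the run is a linear map on $P$ defined over
$\Q$, so its kernel is $FP'$ and its rank is $r$. In particular $r\leq S$, and
we can select $r$ solutions $\phi(\tau_1),\ldots,\phi(\tau_r)$ from the run such
that evaluation at these alone still has kernel $FP'$.

Let $G_1,\ldots,G_r$ be an orthonormal basis of the orthogonal complement of
$FP'$ in $P$, and put $g_i=G_i\circ\phi$. The derivatives of $g_i$ of order less
than $r$ are $O_n(1)$, and so are its divided differences
$g_i[\tau_1,\ldots,\tau_j]$. Hence
\begin{equation}\label{det}
|\det(g_i(\tau_j))|
=|\det(g_i[\tau_1,\ldots,\tau_j])|\prod_{j<j'}|\tau_j-\tau_{j'}|
\ll_n m^{-r(r-1)/2}.
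\end{equation}

Multiplication by $F$ changes the norm of every element of $P'$ by a factor
$\asymp_n\|F\|_I$. So $F\Lambda'$ has covolume
$\asymp_n\Delta'\|F\|_I^{\dim P'}$. By (\ref{sat}), the orthogonal projection of
$\Lambda$ to the span of the $G_i$ is a lattice of covolume
\[
\asymp_n\frac{\Delta}{\Delta'\|F\|_I^{\dim P'}}.
\]
Projecting changes a polynomial by a multiple of $F$, so it does not change the
values at the $r$ selected solutions. Evaluation at them therefore maps the
projected lattice injectively into $\Z^r$. Thus its covolume times the
determinant in (\ref{det}) is at least $1$, which gives
\begin{equation}\label{height}
\|F\|_I^{\dim P'}\ll_n\frac{\Delta}{\Delta'}\,m^{-r(r-1)/2}.
\end{equation}

It remains to estimate the right side. In the following $O(\cdot)$ terms the
constants do not depend on $n$. For both of our pairs $(J,C)$ we have
$C-\gamma J=O(1)$, so the first term of (\ref{covol}) is $O(n)$. The two values
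of $\theta$ differ by $O(n)$. Differentiating $\sigma$, we find
\[
\log_q\frac{\Delta}{\Delta'}=(\kappa-\eps)An^2+O(n),\qquad
A=\frac{e(\gamma+k)^2}{2}+f\Big(\gamma+\frac k2\Big).
\]
By (\ref{dim}) we have $r=(e(\gamma+k)+f)n+O(1)$. Since $e\geq1$ and $f\geq0$,
\[
\frac{(e(\gamma+k)+f)^2}{2}\geq A\geq\frac12.
\]
So $r(r-1)/2\geq An^2-O(n)$, and the power of $m=q^\kappa$ in (\ref{height})
cancels the term $\kappa An^2$. We are left with
\[
\dim P'\cdot\log_q\|F\|_I\leq-\frac{\eps n^2}{2}+O(n)+O_n\Big(\frac1{\log q}\Big).
\]
Fix $n$ so that the first two terms add up to at most $-2$. For large $q$ we get
$\|F\|_I\leq q^{-1/\dim P'}$, and $\dim P'=O(1)$.
\end{proof}

Call a block $I$ of length $mX$ {\em crowded} if some polynomial $F$ of degree
at most $E$, irreducible over $\Q$, vanishes at $Km$ or more solutions over $I$.
We may take $F$ primitive. By Lemma \ref{small}, for large $q$ we have $|F|<1$
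on $I\times[0,V]$. Therefore $F$ vanishes at {\em every} solution over $I$.

The whole interval $I_0=(0,U_0]$ is not crowded. To see this, write a nonzero
$F\in R$ as $\sum b_{ij}B_{ij}$ with $b_{ij}\in\Z$, and choose $b_{ij}\neq0$
with $j$ as large as possible. The coefficient of $u^iv^j$ in $F$ is then
$b_{ij}q^{-\nu}$, where $\nu=\nu(i,j)$. As $i\geq k\nu$ and $j\geq\nu$,
\[
\|F\|_{I_0}\geq U^iV^jq^{-\nu}\geq(U^kV/q)^{\nu}\geq1.
\]
So the conclusion of Lemma \ref{small} cannot hold for $I_0$.

We can now count the solutions. The maximal crowded blocks are pairwise
disjoint. Let $I$ be one of them, with polynomial $F$. It is half of a block
that is not crowded, so $F$ vanishes at fewer than $2K|I|/X$ solutions over that
larger block. These include all the solutions over $I$.

The rest of $I_0$ is a union of blocks of length $X$ that are not crowded. For
each of them, the polynomial of Lemma \ref{aux} has at most $E$ irreducible
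factors, and each factor vanishes at fewer than $K$ solutions over the block.
Altogether,
\[
N\leq EK\,\frac{U_0}{X}\ll\frac UX. \qed
\]

\medskip

\noindent{\em Proof of Theorem \ref{main}.} Put $Z=(x/q)^{1/k}$. For
$1\leq z\leq Z$, let $H(z)$ be the number of pairs of positive integers $(u,v)$
with
\[
u>z,\qquad u^kv\leq x,\qquad u^kv\equiv a\pmod q.
\]
Each $u\leq Z$ occurs in at most $x/(qu^k)+1\leq2x/(qu^k)$ pairs. If $q=1$,
there are no pairs with $u>Z$. Otherwise divide the values $u>Z$ into
$O(\log x)$ ranges $D<u\leq2D$ with $Z\leq D\leq x^{1/k}$. In each range apply
Theorem \ref{count} with $U=2D$ and $V=x/D^k$. This is allowed, since
$1\leq V\leq q$ and $U^kV=2^kx\geq q$. We obtain
\begin{equation}\label{tail}
H(z)\ll\frac{x}{qz^{k-1}}+x^{\eps}\Big(\frac{x}{q^{\sqrt3-1}}\Big)^{1/k}.
\end{equation}

The indicator function of the $k$-free numbers is $\sum_{u^k\mid n}\mu(u)$.
Therefore
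\begin{align*}
Q_k(x;q,a)&=\sum_{\substack{u\leq Z\\ (u,q)=1}}\mu(u)\Big(\frac{x}{qu^k}+O(1)\Big)+O(H(Z))\\
&=\frac xq\prod_{p\nmid q}\Big(1-\frac1{p^k}\Big)+O(Z+H(Z)).
\end{align*}
Since $x/(qZ^{k-1})=Z\leq(x/q^{\sqrt3-1})^{1/k}$, the stated formula follows
from (\ref{tail}). The product is at least $6/\pi^2$, so the ratio of the error
term to the main term is
\[
\ll x^{\eps}\Big(\frac{q^{k+1-\sqrt3}}{x^{k-1}}\Big)^{1/k}.
\]
As $\eps$ is arbitrary, this gives the other two assertions. \qed

\section{Pairs of progressions}

Let $1\leq a_i\leq q_i\leq M$ and $(a_i,q_i)=1$ for $i=1,2$. For a prime $p$,
let $\rho(p)$ be the number of residues $t$ modulo $p^k$ for which $p^k$ divides
at least one of $q_1t+a_1$ and $q_2t+a_2$. Note that $\rho(p)\leq2$.

\begin{theorem}\label{pairs}
Let $T$ be a positive integer. The number of integers $0\leq t<T$ for which
$q_1t+a_1$ and $q_2t+a_2$ are both $k$-free is
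\[
T\prod_p\Big(1-\frac{\rho(p)}{p^k}\Big)
+O\Big((MT)^{\eps}\Big(T^{2/(k+1)}+\big(TM^{2-\sqrt3}\big)^{1/k}\Big)\Big).
\]
In particular, both are $k$-free for some
$0\leq t\ll M^{(2-\sqrt3)/(k-1)+\eps}$.
\end{theorem}

\begin{proof}
Put $z=T^{1/(k+1)}$ and
\[
\lambda(n)=\sum_{u\leq z,\ u^k\mid n}\mu(u).
\]
For $n\leq MT$ the divisor bound gives $\lambda(n)\ll(MT)^{\eps}$. Moreover,
$\lambda(n)$ equals the indicator function of the $k$-free numbers unless
$u^k\mid n$ for some $u>z$. By (\ref{tail}) with $x=q_iT$, the number of $t<T$
for which $q_it+a_i$ is such an exception is
\[
\ll T^{2/(k+1)}+(MT)^{\eps}\big(TM^{2-\sqrt3}\big)^{1/k}.
\]
Up to an admissible error, the number that we want is therefore
\[
\sum_{0\leq t<T}\lambda(q_1t+a_1)\lambda(q_2t+a_2).
\]

The two conditions $u_i^k\mid q_it+a_i$ together define either the empty set or
one residue class modulo $[u_1,u_2]^k$. Let $\delta(u_1,u_2)$ be the density of
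this set. The last sum equals
\[
T\sum_{u_1,u_2\leq z}\mu(u_1)\mu(u_2)\delta(u_1,u_2)+O(z^2).
\]
Removing the restriction $u_1,u_2\leq z$ costs
\[
\ll T\sum_{l>z}l^{-k+\eps}\ll Tz^{1-k+\eps},
\]
which is admissible. By the Chinese remainder theorem, the complete sum is an
Euler product with factors
\[
1-\delta(p,1)-\delta(1,p)+\delta(p,p)=1-\rho(p)/p^k.
\]
This product is at least $\prod_p(1-2/p^2)>0$, which yields the final assertion.
\end{proof}

\section{Remarks}

Theorem \ref{pairs} gives a version of B\'ezout's identity with squarefree
coefficients.

\begin{theorem}
If $2\leq q_1,q_2\leq M$ are coprime, then there are squarefree positive
integers $n_i\ll q_iM^{2-\sqrt3+\eps}$ with $q_2n_1-q_1n_2=1$.
\end{theorem}

\begin{proof}
Choose $1\leq a_i<q_i$ with $q_2a_1-q_1a_2=1$. Then $(a_i,q_i)=1$. Take
$n_i=q_it+a_i$, with $t$ given by Theorem \ref{pairs} for $k=2$.
\end{proof}

A standard construction shows that $\ell_2(q,a)/q$ is unbounded. Let
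$p_0,\ldots,p_{T-1}$ be the first $T$ primes, let $L=\prod p_t^2$, and take a
prime $q\in(L,2L]$. Choose $1\leq a\leq L$ so that $p_t^2\mid qt+a$ for every
$t<T$. Then $\ell_2(q,a)>qT$. Since $\log q\ll T\log T$, we have
\[
\ell_2(q,a)\gg\frac{q\log q}{\log\log q}.
\]

The gap between this example and Theorem \ref{main} is still a power of $q$. Our
exponent comes from the case $\beta=1/2$ of Theorem \ref{count}, where $\omega$
is smallest. A power saving in a neighbourhood of this value would improve
Theorem \ref{main}. Whether $\ell_2(q,a)\ll q^{1+\eps}$ for all $q$ and $a$
remains open.

\begin{thebibliography}{99}

\bibitem{BP}
E.~Bombieri and J.~Pila, The number of integral points on arcs and ovals.
{\em Duke Math. J.} 59 (1989), 337--357.

\bibitem{BD}
D.~Boneh and G.~Durfee, Cryptanalysis of RSA with private key $d$ less than
$N^{0.292}$. {\em IEEE Trans. Inform. Theory} 46 (2000), 1339--1349.

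\bibitem{Bu}
D.~Burguet, A proof of Yomdin--Gromov's algebraic lemma. {\em Israel J. Math.}
168 (2008), 291--316.

\bibitem{Co}
D.~Coppersmith, Small solutions to polynomial equations, and low exponent RSA
vulnerabilities. {\em J. Cryptology} 10 (1997), 233--260.

\bibitem{EV}
J.~Ellenberg and A.~Venkatesh, On uniform bounds for rational points on
nonrational curves. {\em Int. Math. Res. Not.} (2005), 2163--2181.

\bibitem{Er}
P.~Erd\H os, \"Uber die kleinste quadratfreie Zahl einer arithmetischen Reihe.
{\em Monatsh. Math.} 64 (1960), 314--316.

\bibitem{Gr}
M.~Gromov, Entropy, homology and semialgebraic geometry. {\em Ast\'erisque}
145--146 (1987), 225--240.

\bibitem{HB}
D.~R.~Heath-Brown, The least square-free number in an arithmetic progression.
{\em J. Reine Angew. Math.} 332 (1982), 204--220.

\bibitem{Ho}
C.~Hooley, A note on square-free numbers in arithmetic progressions.
{\em Bull. London Math. Soc.} 7 (1975), 133--138.

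\bibitem{HS}
M.~N.~Huxley and P.~Sargos, Points entiers au voisinage d'une courbe plane de
classe $C^n$. {\em Acta Arith.} 69 (1995), 359--366.

\bibitem{Ma}
A.~P.~Mangerel, Squarefree integers in arithmetic progressions to smooth moduli.
{\em Forum Math. Sigma} 9 (2021), e72.

\bibitem{Nu}
R.~M.~Nunes, On the least squarefree number in an arithmetic progression.
{\em Mathematika} 63 (2017), 483--498.

\bibitem{Pr}
K.~Prachar, \"Uber die kleinste quadratfreie Zahl einer arithmetischen Reihe.
{\em Monatsh. Math.} 62 (1958), 173--176.

\bibitem{So}
J.~Solymosi, On distinct consecutive differences. arXiv preprint (March 2005).

\bibitem{Wa}
M.~N.~Walsh, Bounded rational points on curves. {\em Int. Math. Res. Not.}
(2015), 5644--5658; arXiv:1308.0574.

\end{thebibliography}
\end{document}
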